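# Conifold Unification without Supersymmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the resolved and deformed conifolds are the two ends of a continuous family of Ricci-flat metrics that approach the conifold at infinity and never shrink to it. The family breaks supersymmetry. It is regular except at finitely many points, where the topology can change through the cone over the product $S^2\times S^3$. The algebraic constraint that separates the two supersymmetric branches is replaced by a sharp inequality.

## 1. Introduction

The conifold is the Ricci-flat Kähler cone over $T^{1,1}$. Its tip can be replaced by a two-sphere or by a three-sphere, which gives the resolved conifold on $S^2\times\mathbb R^4$ and the deformed conifold on $S^3\times\mathbb R^3$ [2]. Both arise as limits of $G_2$ metrics that obey a common first-order system [3].

Edelstein, Paredes and Ramallo [1] unified them directly, as solutions for D6-branes wrapped on $S^2$ in eight-dimensional gauged supergravity. Supersymmetry imposes an algebraic constraint with two roots, one for each geometry. The two regular branches meet only when both spheres shrink to zero size, at the conifold itself. There are no other invariant Calabi–Yau structures on these two manifolds [4].

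Less is known without supersymmetry. Starting from a linear mode of [5], Dymarsky and Kuperstein [6] found non-Kähler Ricci-flat metrics near the deformed conifold numerically (see also [7]). They asked how far their family extends. The recent rigorous non-Kähler families of [8] carry torsion and solve different equations. Böhm [9] constructed Ricci-flat metrics on the same two manifolds that approach another cone, the *double cone* over the product of round spheres $S^2\times S^3$. Kol [10] proposed such cones as a mechanism for topology change. For a different orbit type, Chi [11] obtained Ricci-flat deformations of a $G_2$ metric, and a Ricci-flat metric joining two cones.

In this letter we keep the ansatz of [1], drop supersymmetry, and prove the following.

**(I)** *There is a continuous path of Ricci-flat metrics from the resolved to the deformed conifold. Every member is asymptotic to the conifold, none is a cone, and only the two ends are supersymmetric. All but finitely many members are complete and smooth, on $S^2\times\mathbb R^4$ or $S^3\times\mathbb R^3$. The others have one singular point, modelled on the double cone.*

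**(II)** *There is a singular metric of this kind that is a limit of smooth solutions on both manifolds. Böhm's two metrics are the corresponding blow-ups at its tip.*

**(III)** *The constraint of [1], written below as $X_1X_2=0$, is replaced by $|X_1X_2|\le\frac12$ for smooth solutions asymptotic to the conifold. The parameter $\zeta_1$ of [6] obeys $|\zeta_1|<\frac12$. Both bounds are optimal.*

Continuity in (I) is in the pointed Gromov–Hausdorff sense, and is smooth away from the singular points. At least one singular member is unavoidable, since the topology changes. The argument uses Böhm's Lyapunov function [9] and a degree count in the spirit of global continuation theory [12]. It has no numerical input.

## 2. D6-branes wrapped on $S^2$ without supersymmetry

The eleven-dimensional metric of [1] is the product of $\mathbb R^{1,4}$ with the $SU(2)\times SU(2)$ invariant metric [13]
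$$ds^2=dt^2+A^2\sum_{i=1,2}(\sigma^i)^2+B^2\sum_{i=1,2}(w^i+g\sigma^i)^2+C^2(w^3+\sigma^3)^2 .\tag{1}$$
Here $\sigma^i=(d\theta,\sin\theta\,d\varphi,\cos\theta\,d\varphi)$, $dw^i=\frac12\epsilon_{ijk}w^j\wedge w^k$, and $A,B,C,g$ depend on $t$. Put $D=AB$, $u=C^2/D$, $V=D^2C$, $H=V'/V$, and
$$X_0=\frac{A^2+B^2(g^2+1)}{2D},\qquad X_1=\frac{Bg}{A},\qquad X_2=\frac{A^2+B^2(g^2-1)}{2D}.\tag{2}$$
Since $X_0^2-X_1^2-X_2^2=1$, $X$ is a point of the hyperbolic plane. The supersymmetry constraint of [1] is $g\,(g^2-1+A^2/B^2)=0$, that is,
$$X_1X_2=0.\tag{3}$$

The scalar curvature and the second fundamental form $L$ of the level sets of $t$ satisfy
$$R=\frac{4X_0}{D}-\frac{C^2(1+2X_2^2)}{D^2}-\frac{X_1^2}{C^2},\qquad |L|^2=\frac{C'^2}{C^2}+\frac{D'^2}{D^2}+|X'|^2 .$$
Ricci flatness consists of the Euler–Lagrange equations of $V(R+H^2-|L|^2)$ and the zero energy condition $H^2-|L|^2=R$. Define $\Box f=f''+Hf'$, $z=\ln(B/C)$, $E=Bg'/A$ and $F=C(1-g^2)/A^2$. The equations are
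$$\begin{aligned}
\Box\ln A&=\frac{1-2g^2\sinh^2z}{A^2}-\frac{E^2+F^2}{2},\\
\Box\ln(B^2C)&=\frac2{B^2}-\frac{C^2}{2B^4}+E^2+\frac{F^2}2,\\
\Box z&=\frac{1-e^{-2z}}{B^2}+\frac{3g^2\sinh2z}{A^2}+\frac{E^2-F^2}2,\\
(B^4Cg')'&=B^2C\,g\Big[4\sinh^2z-\frac{C^2(1-g^2)}{A^2}\Big].
\end{aligned}\tag{4}$$
They imply that $V^2(H^2-|L|^2-R)$ is constant. They are invariant under the group $G=\mathbb Z_2\times\mathbb Z_2$ of sign changes of $X_1$ and $X_2$. These changes are induced by diffeomorphisms, namely $w^{1,2}\to-w^{1,2}$ and the exchange of the two $SU(2)$ factors.

We now remove the scale. Let $\xi=(X,u)$, with metric $|dX|^2+\frac15(d\ln u)^2$. Define $d\eta=V^{-1/5}dt$, $p=d\xi/d\eta$, $h=V^{1/5}H$, and
$$U(\xi)=V^{2/5}R=u^{1/5}\big[4X_0-u(1+2X_2^2)-X_1^2/u\big].$$
Up to scaling, the solutions with $H>0$ are the orbits of the analytic system
$$\frac{\nabla p}{d\eta}=-\frac45hp-\frac12\nabla U,\qquad \frac45h^2=|p|^2+U,\qquad \frac{dh}{d\eta}=-|p|^2 .\tag{5}$$
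The function $h$ is, up to a power, Böhm's Lyapunov function. It decreases strictly on every nonconstant orbit.

The equilibria are the Ricci-flat cones. They solve
$$X_1(2u-X_0)=0,\qquad X_2(uX_0-1)=0,\qquad 3u(1+2X_2^2)-2X_1^2/u=2X_0 .$$
If exactly one of $X_1,X_2$ were nonzero, we would get $X_0^2=\frac89$ or $\frac34$, which is impossible. Two cases remain.

- The conifold $T$ has $X_1=X_2=0$, $u=\frac23$ and $U=\frac{10}3(\frac23)^{1/5}$.
- The double cone $P$ has $X_1=X_2=u=2^{-1/2}$ and $U=5\cdot2^{-3/5}$. Equivalently $g=1$, $A=t/2$ and $B=C=t/\sqrt8$. Its $G$-orbit consists of four equilibria.

In particular $h_T<h_P$. The linear modes are $t^\nu$, where
$$\begin{aligned}\nu(\nu+4)&=-3,\,-4,\,12&&\text{for }\ \delta X_1,\ \delta X_2,\ \delta u\ \text{ at }T,\\ \nu(\nu+4)&=-8,\,8,\,40&&\text{for }\ \delta\ln(A^3/B^2C),\ \delta g,\ \delta z\ \text{ at }P.\end{aligned}$$
Both equilibria are therefore hyperbolic. The unstable manifold has dimension one at $T$ and two at $P$.

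Let $\mathcal S$ be the set of points whose forward orbit has $h\ge h_T$ for as long as it exists. On such an orbit $\int|p|^2d\eta$ is finite. Hence $\xi$, and by (5) also $p$, is bounded on bounded intervals, and the orbit exists for all positive $\eta$. It follows that $\mathcal S$ is closed. We claim that
$$\mathcal S\cap\{h\le h_1\}\ \text{ is compact for every }h_1.\tag{6}$$
This is a dynamical analogue of the Palais–Smale property of [14].

By (5) it suffices to bound $\xi$. Suppose that a sequence of initial values of $\xi$ goes to infinity. On one of the first $N$ unit intervals of $\eta$ we have $\int|p|^2\le h_1/N$, and up to then $\xi$ has moved by at most $\sqrt{Nh_1}$. Letting $N\to\infty$ slowly, we obtain unit intervals on which $\xi\to\infty$ and $\int|p|^2\to0$. Average over them with a fixed bump function, and set
$$m_0=\langle u^{1/5}X_0\rangle,\quad m_1=\langle u^{-4/5}X_1^2\rangle,\quad m_2=\langle u^{6/5}X_2^2\rangle,\quad m_3=\langle u^{6/5}\rangle,\quad m_4=\langle u^{1/5}/X_0\rangle .$$
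By (5), $\bar U=\langle U\rangle=4m_0-m_1-2m_2-m_3$ is eventually bounded between positive constants.

If $f(\xi)$ has bounded gradient and Hessian, integrating (5) by parts gives $\langle\nabla U\cdot\nabla f\rangle\to0$. The choices $f=\ln u$ and $f=\ln X_0$ yield, up to $o(1)$,
$$m_3+2m_2-m_1=\tfrac15\bar U,\qquad 4m_0-2m_1=\tfrac65\bar U,\qquad m_2+m_4=\tfrac3{10}\bar U .$$
Thus $m_2$ is bounded, $m_3=m_1+O(1)$ and $m_0=\frac12m_1+O(1)$.

The oscillations of $\ln u$ and $\ln X_0$ on the interval tend to zero, so $|X_1|\le X_0$ gives $m_1m_3\le(1+o(1))m_0^2$. This forces $m_1$ to be bounded, and hence also $m_0$ and $m_3$. Therefore $u$ and $u^{1/5}X_0$ are bounded above. Finally,
$$\tfrac15\bar U-o(1)\le m_3+2m_2\le2\langle u^{6/5}X_0^2\rangle=O(u^{4/5})$$
bounds $u$ from below. So $\xi$ is bounded, a contradiction. This proves (6).

By LaSalle's principle, $\mathcal S$ is exactly the set of points that converge to an equilibrium. Near $T$, the local stable manifold is the zero set of a $G$-invariant analytic function $\phi$ with $d\phi\ne0$. A nearby orbit with $\phi\neq0$ leaves along the branch of the unstable manifold selected by the sign of $\phi$, and so reaches $h<h_T$. Hence $\mathcal S=\{\phi=0\}$ near $T$.

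## 3. Regular solutions and a bound on the algebraic constraint

We close the metric at $t=0$ on a sphere $S^2$ or $S^3$, called the bolt. The boundary conditions are
$$\begin{aligned}
S^2:&\quad A=\lambda^{-1/2}e^\alpha,&& B^2C=(t/2)^3e^\beta,&& g=g_0+O(t^2),\\
S^3:&\quad A=te^\alpha,&& B^2C=\lambda^{-3/2}e^\beta,&& g=1-\lambda\chi,\quad\chi=yt^2+O(t^4).
\end{aligned}$$
In both cases $\alpha,\beta=O(t^2)$, $z=qt^2+O(t^4)$, and all these functions are even. In these variables (4) is analytic in $\lambda$, including at $\lambda=0$.

Up to $O(t^2)$, the equations at the $S^2$ bolt are
$$\alpha''+\tfrac3t\alpha'=\lambda,\quad g''+\tfrac5tg'=-\lambda g_0(1-g_0^2),\quad z''+\tfrac3tz'=\tfrac8{t^2}z,\quad \beta''+\tfrac6t\beta'+\tfrac4{t^2}\beta=-\tfrac6t\alpha'.\tag{7}$$
At the $S^3$ bolt, where $E^2\simeq\lambda\chi'^2/t^2$ and $F^2\simeq4\lambda\chi^2/t^4$, they are
$$\begin{aligned}&\chi''=\tfrac2{t^2}\chi,&& z''+\tfrac2tz'-\tfrac6{t^2}z=\tfrac12(E^2-F^2),\\
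&\beta''+\tfrac2t\beta'=\tfrac32\lambda+E^2+\tfrac12F^2,&&\alpha''+\tfrac4t\alpha'+\tfrac2{t^2}\alpha=-\tfrac1t\beta'-\tfrac12(E^2+F^2).\end{aligned}\tag{8}$$
Both systems are triangular, and no indicial exponent exceeds 2. The exponent 2 occurs only for $z$ and $\chi$. It causes no obstruction, because $E^2=F^2$ at $t=0$.

Write each unknown, minus its initial value, as $t^2$ times a function of $s=t^2$. We obtain an analytic first-order system $s\,dY/ds=\Xi(s,Y)$ with $\Xi(0,Y_0)=0$, in which $\partial_Y\Xi(0,Y_0)$ has no positive eigenvalue. By the Briot–Bouquet theorem [15], it has a unique analytic solution with $Y(0)=Y_0$, which depends analytically on the parameters. The zero energy condition holds, since the constant $V^2(H^2-|L|^2-R)$ is $O(t^2)$.

These metrics are smooth for $\lambda>0$. After a gauge rotation, and with $n\in S^2\subset\mathbb R^3$, (1) reads
$$dt^2+A^2dn^2+B^2\,|w+(g-1)\,n\times dn|^2+(C^2-B^2)(n\cdot w)^2 .$$
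At the $S^2$ bolt, $t^2w$ is smooth on $\mathbb R^4$, while $B^2-t^2/4$ and $C^2-B^2$ are even and $O(t^4)$. At the $S^3$ bolt, $tn$ and $t^2n\times dn$ are smooth on $\mathbb R^3$, while $A^2-t^2=O(t^4)$ and $g-1$ and $C^2-B^2$ are $O(t^2)$.

A change of scale multiplies $\lambda$ and $q$ by a common factor. Setting $\lambda=1$ leaves two parameter planes, $\Pi_2=\{(g_0,q)\}$ and $\Pi_3=\{(y,q)\}$. The reflection of $X_1$ acts on $\Pi_2$ by $g_0\to-g_0$. The reflection of $X_2$ acts on $\Pi_3$ by $(y,q)\to(1-y,\,q+\frac12-y)$. The fixed lines $\ell_2=\{g_0=0\}$ and $\ell_3=\{y=\frac12\}$ consist precisely of the solutions that satisfy (3).

On every bolt solution $h\to\infty$ as $t\to0$. Let $Z_j\subset\Pi_j$ be the set of solutions that converge to $T$, and $Y_j$ the set of those that converge to a double cone. All of these are complete. Both $Y_j$ and $Z_j\cup Y_j$ are closed, being defined by $h\ge h_P$ and $h\ge h_T$ for all time.

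Consider a solution that ends at a cone, and starts at a bolt or at a double cone. At a cone $|g|$ equals $0$, $\frac13$ or $1$. By (4), $(B^4Cg')'$ has the sign of $g$ wherever $|g|>1$. So $|g|$ has no interior maximum above 1, and if $|g_0|>1$ it increases forever. Hence $|g|\le1$.

The same holds after reflecting $X_2$, which turns an $S^2$ bolt into one where $g\to0$. Since $g=X_1/(X_0-X_2)$, we obtain $|X_1|+|X_2|\le X_0$, or equivalently
$$|X_1X_2|\le\tfrac12 .\tag{9}$$
In particular $|g_0|\le1$ and $0\le y\le1$ on $Z_j\cup Y_j$.

These last bounds are strict on $Z_j$. Suppose that $g_0=1$ or $y=0$. As $g\to0$ at infinity, we have $1-g=ct^k+\dots$ with $c>0$, where $k\ge2$ in the first case and $k\ge4$ in the second. But near $t=0$, (4) gives
$$\big(B^4C(1-g)'\big)'\le2B^2C^3(1-g)/A^2 ,$$
which fails at leading order. By symmetry,
$$|g_0|<1\ \text{ on }Z_2,\qquad 0<y<1\ \text{ on }Z_3 .\tag{10}$$

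We next show that $q$ is bounded on $Z_j\cup Y_j$. Otherwise we rescale a sequence so that $q=\pm1$ and $\lambda\to0$. A subsequence converges to a solution with $\lambda=0$, which has $H\ge0$ wherever it exists.

At the $S^3$ bolt this limit has $g=1$, $\beta=0$ and
$$(A^2)''=2-4\sinh^2z,\qquad (A^2z')'=3\sinh2z,\qquad (A^2)'\ge0 .$$
The first and third relations bound $\int\sinh^2z\,dt$ on bounded intervals, so the solution exists for all $t$. They also give $A\le t$. The second shows that $|z|$ increases, with $|z'|\ge c/t$ for large $t$. Then $(A^2)''\to-\infty$, a contradiction.

At the $S^2$ bolt the limit has $\alpha=0$, and the four-dimensional fibre is Taub–NUT:
$$dt^2=\Big(\frac1{2r}+q\Big)dr^2,\qquad B^2=r\Big(\frac12+qr\Big),\qquad C^2=\frac r{2+4qr}.$$
For $q=-1$, $B^2C\to0$ as $r\to\frac12$, which contradicts $H\ge0$.

For $q=1$ we use Bishop–Gromov comparison. There are only two asymptotic cones, so all balls in the sequence have volume at least $c\rho^6$, where $\rho$ is the radius and $c>0$ is fixed. A ball centred on the bolt lies in $\{t\le\rho\}$, over a disc of radius $\rho/\min_{[0,\rho]}A$ in the unit two-sphere. In the limit its volume is at most a constant times $\rho^2\int_0^\rho B^2C\,dt=O(\rho^5)$, again a contradiction.

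We conclude that **$Z_j\cup Y_j$ is compact.**

## 4. Solutions of the algebraic constraint

As an auxiliary step we need the solutions on the lines $\ell_j$. They keep $X_1=0$ or $X_2=0$, so they cannot reach a double cone. We follow their deviations $e_i$ from the first-order supersymmetry equations. Write $m=1/C$.

**The line $\ell_2$.** Put $k_1=C/2A^2$, $k_2=C/2B^2$, and
$$e_1=\frac{A'}A-k_1,\qquad e_2=\frac{B'}B-k_2,\qquad e_3=m-k_1-k_2-\frac{C'}C-e_1-e_2 .$$
Then (4) becomes
$$e_i'=-(H-2k_i)e_i+2k_ie_3\quad(i=1,2),\qquad e_3'=-He_3+2m(e_1+e_2).\tag{11}$$
From (7), $\alpha\simeq t^2/8$ and $\beta\simeq-t^2/12$. Together with (11) this gives
$$(e_1,e_2,e_3)\simeq2(q-q_*)\,t\,\big(\tfrac{t^2}{12},1,1\big),\qquad q_*=\tfrac1{24}.$$
The value $q_*$ is the resolved conifold.

For $q\ne q_*$, all three $e_i$ keep the sign of $q-q_*$, because the off-diagonal coefficients in (11) are positive. If such a solution converged to $T$, we would have $t(H,k_i,m)\to(5,1,3)$ and $te_i\to0$. But then $\Psi=3e_1+3e_2+2e_3$ would obey $t\Psi'=(1+o(1))\Psi$, and $|\Psi|$ would grow. This is impossible.

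**The line $\ell_3$.** Put $X_1=\sinh x$, $k=C/D$, and
$$e_1=\frac{D'}D-k,\qquad e_2=x'+m\sinh x,\qquad e_3=2\Big(m\cosh x-k-\frac{C'}C\Big)-e_1 .$$
The equations of motion and the zero energy condition become
$$\begin{aligned}
e_1'&=-He_1+ke_3,\\
e_2'&=-He_2+m(e_2\cosh x+2e_1\sinh x),\\
e_3'&=-(H-k)e_3+m(4e_1\cosh x+2e_2\sinh x),\\
(k+e_1)e_3&=m(2e_1\cosh x+e_2\sinh x)+\tfrac12(e_1^2-e_2^2).
\end{aligned}\tag{12}$$
From (8), $\alpha\simeq-t^2/6$ and $\beta\simeq t^2/2$, so that
$$(e_1,e_2,e_3)\simeq\tfrac53(q-q_*)\,t\,(1,1,3),\qquad q_*=\tfrac1{10}.$$
Now $q_*$ is the deformed conifold.

If $q>q_*$, then $x$ and the $e_i$ stay positive. Indeed, $x$ cannot reach zero while $e_2>0$, and the off-diagonal coefficients are positive while $x>0$.

If $q<q_*$, then $e_3$ and $2e_1\pm e_2$ stay negative. The third equation keeps $e_3<0$ as long as $|e_2|\le-2e_1$. At a first zero of $2e_1\pm e_2$, the fourth equation gives $ke_3\le2me_1e^{\mp x}$. There we would have
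$$(2e_1\pm e_2)'=2ke_3-2me_1e^{\mp x}\le ke_3<0,$$
which is absurd.

Convergence to $T$ would mean $t(H,k,m)\to(5,2,3)$, $x\to0$ and $te_i\to0$. Then $\Psi=2e_1+e_3$ would obey
$$t\Psi'=(1+o(1))\Psi+2tm\,e_2\sinh x .$$
The last term is positive for $q>q_*$ and is $o(\Psi)$ for $q<q_*$. So $|\Psi|$ would grow, which is again impossible.

Thus **$Z_j\cap\ell_j$ is a single point**, the supersymmetric solution.

We also need the behaviour on either side of this point. On both lines the quantity
$$\kappa=\frac{D'}D-\frac CD\sqrt{1+X_2^2}$$
has the sign of $q-q_*$ for all $t$, since it equals $e_1+e_2$ on $\ell_2$ and $e_1$ on $\ell_3$. The unstable mode $\delta\ln u=\epsilon t^2$ of $T$ has $\kappa\simeq-\frac85\epsilon t$. Hence **the solutions with $q$ slightly above and slightly below $q_*$ leave $T$ along opposite branches.**

## 5. The transition through the double cone

Fix $h_*$ with $h_T<h_*<h_P$, and let $\Sigma=\{h=h_*\}$. A bolt solution outside $Y_j$ crosses $\Sigma$ exactly once. This defines continuous maps
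$$\pi_j:\Pi_j\setminus Y_j\to\Sigma .$$
The unstable manifolds of the four double cones meet $\Sigma$ in four disjoint circles, which $G$ permutes. Call their union $\Lambda$. An orbit that passes close to a hyperbolic equilibrium without converging to it leaves close to its unstable manifold. So $\pi_j$ approaches $\Lambda$ as the parameter approaches $Y_j$.

By (6), the set $\mathcal W=\mathcal S\cap\Sigma$ is compact, and all its points converge to $T$. Compose $\phi$ with the flow for a fixed long time. This gives a continuous $G$-invariant function $f$ on a neighbourhood of $\mathcal W$ in $\Sigma$, with zero set $\mathcal W$. By Section 4, $f\circ\pi_j$ changes sign along $\ell_j$ at the supersymmetric point.

The set $\Gamma=\Lambda\cap\mathcal W$ represents the metrics with a double cone at the tip and the conifold at infinity. It is finite. To see this, label the orbits leaving $P$ by an analytic circle. Those converging to $T$ form a closed subset that is locally cut out by an analytic equation, so it is finite or the whole circle. It is not the whole circle, because the unstable mode $\delta g>0$ produces orbits that violate $|g|\le1$.

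The moduli space of interest is
$$\mathcal M=\Gamma\ \cup\ G\,\pi_2(Z_2)\ \cup\ G\,\pi_3(Z_3)\ \subset\ \mathcal W .$$
It is compact, since $Z_j\cup Y_j$ is compact and $\pi_j(Z_j)$ can accumulate outside itself only on $\Gamma$. Moreover, $\mathcal M\setminus\Gamma$ is a finite disjoint union of relatively closed copies of $Z_2$ and $Z_3$.

Let $\mathcal M'\subset\mathcal M$ be open, closed and $G$-invariant. Choose a small $G$-invariant open set $\mathcal N\subset\Sigma$ with $\mathcal N\cap\mathcal M=\mathcal M'$, whose boundary misses $\mathcal M$. Define a map to the circle $\mathbb R\cup\{\infty\}$ by
$$\Phi=\frac f{\operatorname{dist}(\,\cdot\,,\Sigma\setminus\mathcal N)}\ \text{ on }\mathcal N,\qquad \Phi=\infty\ \text{ elsewhere},\tag{13}$$
using a $G$-invariant distance. It is continuous outside $\mathcal W\cap\partial\mathcal N$. In particular it is continuous near $\Lambda$ and on the images of $\pi_2$ and $\pi_3$. Orient the four circles of $\Lambda$ compatibly with $G$. Then $\Phi$ has the same winding number $N(\mathcal M')$ on each.

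Take a half-disc $\Delta_j\subset\Pi_j$ with its diameter on $\ell_j$, so large that its arc lies beyond $Z_j\cup Y_j$. We compute the winding number of $\Phi\circ\pi_j$ on $\partial\Delta_j$ in two ways.

First, the only possible zero on $\partial\Delta_j$ is the supersymmetric point, where the sign changes. So the winding number is $\pm1$ if that solution belongs to $\mathcal M'$, and $0$ otherwise.

Second, $Y_j\cap\Delta_j$ is a compact subset of the interior of $\Delta_j$. Cover it by small squares. Then $\partial\Delta_j$ is homologous in $\Delta_j\setminus Y_j$ to a cycle arbitrarily close to $Y_j$, whose image is arbitrarily close to $\Lambda$. Being a union of circles, $\Lambda$ is a retract of a neighbourhood, and close to $\Lambda$ the retraction changes $\Phi$ only by a homotopy. The retracted cycle covers the four circles a total of $n_j$ times, counted with sign. One cycle serves for any finite number of sets $\mathcal M'$. Therefore
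$$n_j\,N(\mathcal M')=\begin{cases}\pm1&\text{if the supersymmetric point of }\ell_j\text{ lies in }\mathcal M',\\ 0&\text{otherwise.}\end{cases}\tag{14}$$
Taking $\mathcal M'=\mathcal M$ gives $N(\mathcal M)=\pm1$. In particular $\Gamma$ is not empty.

Suppose that the connected component of the resolved conifold in $\mathcal M$ contained no $G$-image of the deformed conifold. Since $\mathcal M$ is compact, it would split into two invariant compact sets $\mathcal M'$ and $\mathcal M''$, with the resolved conifold in the first and the deformed conifold in the second. Then (14) would give
$$n_2N(\mathcal M')=\pm1,\qquad n_3N(\mathcal M')=0,\qquad n_3N(\mathcal M'')=\pm1 .$$
The first two equations imply $n_3=0$, which contradicts the third. So the two conifolds lie in one component.

This component is path connected. Each $Z_j$ is locally the zero set of an analytic function, hence locally connected [16]. The component is thus a compact connected metric space that is locally connected outside the finite set $\Gamma$. Such a space is locally connected everywhere, and any two of its points are joined by an arc [17]. An arc meets $\Gamma$ only finitely many times. Passing to a subarc, we may assume that its interior contains no $G$-image of either supersymmetric solution.

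Normalize each metric on the arc by $V=1$ at $\Sigma$. None is a cone, since $h$ is not constant on it. Continuous dependence on initial data gives smooth continuity at the regular members, and away from the tip at the singular ones.

For Gromov–Hausdorff continuity at a singular member, note that $(V^{1/5})'=h/5$ implies $t\le5V^{1/5}/h_T$, with $t$ measured from the bolt or the tip. The region enclosed by a small level set close to the double cone therefore has small diameter, uniformly for all nearby members.

Finally, the interior members have no parallel spinor. Such a spinor would pass to the asymptotic cone, whose holonomy is $SU(3)$, and so would be unique up to a factor for each chirality. It would then be $SU(2)\times SU(2)$ invariant, and (3) would hold by [1] (see also [4]). This fails near the tip of a singular member. For a smooth member it forces a supersymmetric endpoint, by Section 4. This proves (I).

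We turn to the blow-ups. The parameters $b_2=(1,0)\in\Pi_2$ and $b_3=(0,0)\in\Pi_3$ give $g\equiv1$ and $B\equiv C$. These are Böhm's metrics. On this locus $U=V^{2/5}(2/A^2+3/2B^2)$ has its minimum at $P$, so both solutions converge to $P$. Around them, (4) linearizes to
$$(B^4C\,\delta g')'=\frac{2B^2C^3}{A^2}\,\delta g,\qquad \Box\,\delta z=\Big(\frac2{B^2}+\frac6{A^2}\Big)\delta z .$$
For any nonzero variation of the two parameters, $|\delta g|$ or $|\delta z|$ is therefore increasing. Variations tangent to the stable manifold of $P$ decay. So $\Pi_j$ is transverse at $b_j$ to that manifold, which has codimension two.

A small loop around $b_j$ thus links the stable manifold once. By the Hartman–Grobman theorem, its image under $\pi_j$ retracts with degree $\pm1$ onto the circle of $\Lambda$ belonging to $P$.

Since $N(\mathcal M)\neq0$, this circle contains a point $\gamma\in\Gamma$ at which $f$ changes sign. Use (13) with $\mathcal N$ an arbitrarily small neighbourhood of $G\gamma$. Then $\Phi$ is continuous near $\Lambda$ and winds once on the circle. Hence $\Phi\circ\pi_j$ vanishes somewhere on every sufficiently small loop around $b_j$.

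For both $j=2$ and $j=3$, we obtain points of $Z_j$ that converge to $b_j$ and whose images converge to the same $\gamma$. At the scale of the bolt these metrics converge to Böhm's, and at the scale of $\Sigma$ they converge to the singular metric $\gamma$. This proves (II).

It also shows that (9) and (10) are optimal, because Böhm's metrics have $X_1X_2=\frac12$. The parameter of [6] is defined, up to sign, by
$$\tfrac12\ln(g^2+A^2/B^2)\simeq\zeta_1\tau^2,\qquad d\tau=dt/C,$$
at the $S^3$ bolt. Thus $|\zeta_1|=|\frac12-y|$, and (III) follows.

## 6. Summary and discussion

With supersymmetry, the resolved and deformed conifolds are the two roots of $X_1X_2=0$, and one passes between them through the conifold. The full equations of motion replace this constraint by $|X_1X_2|\le\frac12$. The two geometries then lie on a single arc of Ricci-flat metrics with the same asymptotic cone. The topology changes at a metric that still has a finite scale. Its tip is Kol's double cone, with volume density $1/\sqrt2$, compared with $16/27$ for the conifold.

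The construction proves the existence of non-supersymmetric metrics of the kind found numerically in [6], together with their counterparts on the resolved conifold. It also bounds their family. The largest value of $\zeta_1$ plotted in [6] is about $0.19$, while the supremum over all solutions in the ansatz is $\frac12$.

Some questions remain open. We have not shown that the singular metric is unique, that the arc in (I) has only one singular member, or that every value allowed by (10) occurs. We have also not studied stability. It would be interesting to add three-form fluxes, as in [6], and to identify the double cone transition in the dual gauge theory.
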